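\documentclass[letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{lem}{Lemma}
\newtheorem{crl}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}

\title{Every Jordan curve inscribes a rhombus in every direction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
By comparing minimax values of generating functions, we show that every continuous Jordan curve inscribes a trapezoid whose diagonals have any two prescribed directions and whose parallel sides have any prescribed ratio. Taking the ratio to be $1$, we get a rhombus with diagonals in any two perpendicular directions. This settles the case left open by Fung, and solves the square peg problem in the Minkowski plane. We also obtain Minkowski rectangles of every other aspect ratio, if their four distinct vertices are allowed to lie on one light ray.
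\end{abstract}

\section{Introduction}

Inscribed rhombi exist in all Jordan curves \cite{nielsen}. For piecewise analytic curves, Emch \cite{emch} found them by tracing the midpoints of the vertical chords and the midpoints of the horizontal chords, and noting that these two \emph{medians} cross. Once the directions of its diagonals are prescribed, a rhombus has four degrees of freedom, just as a square does, and it is natural to ask whether every Jordan curve still has one. Fung \cite{fung} extended Emch's argument to continuous curves. He showed that the answer is yes unless the curve has a \emph{special corner}, a point through which the two lines in the prescribed directions meet the curve nowhere else. At such a point the medians start together, and the crossing argument breaks down. For an arbitrary curve, Fung obtained an open interval of directions and left the other directions open.

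This question is the square peg problem for the Minkowski plane, meaning $\R^2$ with the quadratic form $xy$. The light rays are the horizontal and vertical lines, and the squares are the rhombi with diagonals along light rays. In the Euclidean plane, rectangles of every aspect ratio are known to exist in smooth curves \cite{GL} and in a class containing the rectifiable curves \cite{AI}, while an arbitrary Jordan curve is known to have a set of aspect ratios of positive measure \cite{GL2}. The hyperbolic and spherical analogues in \cite{NS} assume smoothness.

We answer the question with no hypothesis on the curve, and for trapezoids as well as rhombi. If the medians do not cross, we run a smooth arc between them and compare areas near the corner. Using area where parity fails is an idea of Tao \cite{tao}, and the symplectic view of peg problems is due to Greene and Lobb \cite{GL}. Our comparison is a local relative of Tao's periodic conjectures, which were proved with Floer homology in \cite{periodic,NS2,valerio}. It uses sums and Legendre-type transforms of generating functions, operations studied in \cite{lim}. A second and more elementary argument treats the other Minkowski rectangles, although there we cannot exclude four distinct collinear points. The Euclidean square peg problem remains open.

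We fix $0<s<1$. For arcs $\alpha$ and $\beta$, the vertical and horizontal medians are
\begin{align*}
V(\alpha,\beta)&=\{(1-s)p+sq : p\in\alpha,\ q\in\beta,\ x(p)=x(q)\},\\
H(\alpha,\beta)&=\{(1-s)p+sq : p\in\alpha,\ q\in\beta,\ y(p)=y(q)\}.
\end{align*}
An arc \emph{crosses} a closed strip if it joins the two boundary lines and otherwise lies in the interior. If $\alpha$ and $\beta$ cross a vertical strip, then $V(\alpha,\beta)$ has one point on each boundary line, and we call these its \emph{ends}. The same goes for $H$ and horizontal strips. For an oriented arc $\sigma$ and $\e<\delta$, we write $\sigma_x[\e,\delta]$ for the subarc from its last visit to $x=\e$ to its first visit to $x=\delta$, provided that these occur in this order. We define $\sigma_y[\e,\delta]$ likewise.

\section{The Proofs}

\begin{thm}
Let $\gamma\subset\R^2$ be a Jordan curve, and let two non-parallel lines be given. Then there are points $B\neq T$ and $L\neq R$ on $\gamma$ such that $BT$ is parallel to the first line, $LR$ is parallel to the second, and
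$$(1-s)B+sT=(1-s)L+sR.$$
\end{thm}

These points are the vertices of a convex trapezoid whose parallel sides $BL$ and $TR$ are in the ratio $s:(1-s)$.

The proof needs two lemmas and some standard facts. Call a $C^1$ function $F$ on $\R^N$ \emph{almost quadratic} if $\nabla(F-Q)$ is bounded for some nondegenerate quadratic form $Q$. For $a\ll0$, the homology $H_*(\R^N,\{F\le a\};\Z/2)$ has a single nonzero class. The \emph{minimax} $c(F)$ is the infimum of the levels $t$ such that this class can be represented in $\{F\le t\}$. It has the following properties \cite{viterbo,roos}.
\begin{enumerate}
\item[(a)] $c(F)$ is a critical value of $F$, and $|c(F)-c(F')|\le\sup|F-F'|$.
\item[(b)] $c(tF)=t\,c(F)$ for real $t\ne0$, and $c(F+F')=c(F)+c(F')$ when $F$ and $F'$ depend on separate variables.
\item[(c)] If $Q$ is the sum of a positive definite form in some variables $v$ and a form in the remaining variables, then $c(F)\le c(F(v_0,\cdot))$ for every $v_0$.
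\end{enumerate}

A \emph{track} is a smooth, properly embedded copy of $\R$ in the plane which arrives from the lower left along a ray of slope $1$ and leaves to the upper right along a ray of slope $1$. A \emph{generating function} of a track $\Lambda$ is a smooth function $S(x,\xi)$ on $\R\times\R^N$ with two properties. First, $S-x^2/2-Q(\xi)$ has bounded gradient for some nondegenerate quadratic form $Q$. Second, $(x,\xi)\mapsto(x,\partial_xS)$ is a diffeomorphism from $\{\partial_\xi S=0\}$ onto $\Lambda$. Through this diffeomorphism $S$ becomes a primitive of $y\,dx$ on $\Lambda$, and we write $S(p)$ for its value at $p\in\Lambda$.

We use the existence theorem of Chaperon and Sikorav \cite{chaperon,sikorav} in the following form. The images of the $x$-axis under a compactly supported Hamiltonian isotopy of $\R^2$ are generated by functions $Q(\xi)+E_t(x,\xi)$, where $E_t$ is bounded, has bounded gradient, and is continuous in $t$ in the uniform norm.

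\begin{lem}
Let $\Lambda_0$ and $\Lambda_1$ be tracks transverse to the line $x=m$. Suppose that they share an oriented subarc $J$ whose interior contains all their points on this line, and let $p$ be the first of these points. Then they have generating functions $S_0$ and $S_1$ with
$$c(S_0(m,\cdot))-S_0(p)=c(S_1(m,\cdot))-S_1(p).$$
\end{lem}

\begin{proof}
The part of each track before $J$ lies in the unbounded component of $\{x<m\}\setminus J$, and the part after $J$ lies in the unbounded component of $\{x>m\}\setminus J$. Both components are simply connected. Hence the tracks are joined by a smooth family of tracks $\Lambda_t$ which contain $J$ and meet $x=m$ only in $J$.

Choose a smooth family of functions $g_t$, with $g_t'(x)-x$ constant near each end of $\R$, such that $(x,y)\mapsto(x,y-g_t'(x))$ carries $\Lambda_t$ to a curve that agrees with the $x$-axis outside a compact set and has $\int y\,dx=0$. These curves form an exact family, so they are images of the $x$-axis under a compactly supported Hamiltonian isotopy. Thus $\Lambda_t$ has a generating function $S_t=g_t+Q+E_t$. By (a), the number $c(S_t(m,\cdot))-S_t(p)$ is continuous in $t$ and is one of the finitely many integrals of $y\,dx$ along $J$ from $p$ to a point on $x=m$. It is therefore constant.
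\end{proof}

The next lemma restricts the order in which the medians can leave a corner. For two straight segments, it amounts to the inequality between the arithmetic and harmonic means of their slopes.

\begin{lem}
Let $\alpha,\beta,\kappa$ be arcs which start at the origin and otherwise lie in the open quadrant $x,y>0$. Suppose that $\kappa$ is smooth away from the origin and meets $V(\alpha,\beta)\cup H(\alpha,\beta)$ only at the origin. Then the following statements cannot both hold for all small $\delta>0$ and all $\e>0$ that are small in terms of $\delta$.
\begin{enumerate}
\item[(i)] Each end of $V(\alpha_x[\e,\delta],\beta_x[\e,\delta])$ is below the corresponding end of $\kappa_x[\e,\delta]$.
\item[(ii)] Each end of $H(\alpha_y[\e,\delta],\beta_y[\e,\delta])$ is to the left of the corresponding end of $\kappa_y[\e,\delta]$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that they do. The times of the first and last visits of an arc to $x=r$ or $y=r$ are monotone in $r$. Call $r$ \emph{generic} if all these times are continuous at $r$ for $\alpha$ and $\beta$, and $r$ is a regular value of both coordinates on $\kappa$. Almost every small $r>0$ is generic.

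Fix a small generic $\delta$ such that each of the three arcs meets both $x=\delta$ and $y=\delta$. Then fix a generic $m\in(0,\delta)$ so small that each arc stays in $x>m$ once it has met either of these two lines.

Next, take a small closed disc in the open quadrant which misses both medians and the lines $x=m$, $x=\delta$, $y=\delta$, and which meets $\kappa$ in one subarc, preceding the first visit of $\kappa$ to $x=m$. Perturbing $\kappa$ inside this disc gives a smooth arc $\kappa'$ along which the integral of $y\,dx$ is larger by some $w>0$. The number $w$ is now fixed.

Let $\eta>0$ be small compared with $m$ and with the distance from the disc to the axes. All $O(\cdot)$ terms below have absolute constants. Choose a generic $\e$ so small that (i) and (ii) hold and each arc lies in $[0,\eta)^2$ up to its last visits to $x=\e$ and $y=\e$.

Replace $\alpha$ and $\beta$ by uniformly close smooth embedded arcs, transverse to the five lines $x=\e,m,\delta$ and $y=\e,\delta$. Since $\e$ and $\delta$ are generic, the subarcs in (i) and (ii) move only slightly. By compactness, if the approximation is close enough then (i) and (ii) persist, and the two medians appearing there still miss $\kappa$ and $\kappa'$.

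Extend $\alpha_x[\e,\delta]$, $\beta_x[\e,\delta]$, $\kappa_x[\e,\delta]$ to tracks $\alpha^v,\beta^v,\kappa^v$. Outside the strip $\e\le x\le\delta$ we take these to be graphs over $x$, which become rays of slope $1$ after a very short bend. In the same way, extend $\alpha_y[\e,\delta]$, $\beta_y[\e,\delta]$, $\kappa'_y[\e,\delta]$ by graphs over $y$ to tracks $\alpha^h,\beta^h,\kappa^h$. Then $V(\alpha^v,\beta^v)$ misses $\kappa^v$, and near infinity it consists of two rays lying below those of $\kappa^v$. Similarly $H(\alpha^h,\beta^h)$ misses $\kappa^h$, and its two rays lie to the left of those of $\kappa^h$, hence above them.

For each $\sigma\in\{\alpha,\beta,\kappa\}$, Lemma 1 applies to $\sigma^v$ and $\sigma^h$. It gives generating functions $S^v_\sigma$ and $S^h_\sigma$, which we normalize to vanish at the unique point where the track meets $x=0$. Put
$$f^v_\sigma=c(S^v_\sigma(m,\cdot)),\qquad f^h_\sigma=c(S^h_\sigma(m,\cdot)).$$
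Then $f^h_\sigma-f^v_\sigma$ is the difference between the integrals of $y\,dx$ along the two tracks, taken from $x=0$ to the first visit to $x=m$. Both integrals are over embedded arcs crossing the strip $0\le x\le m$, so they are the signed areas under these arcs. Apart from the perturbation of $\kappa$, the arcs differ only in initial pieces contained in $[-2\eta,2\eta]^2$. Therefore
\begin{equation}\label{areas}
f^h_\alpha-f^v_\alpha=O(\eta^2),\qquad f^h_\beta-f^v_\beta=O(\eta^2),\qquad f^h_\kappa-f^v_\kappa=w+O(\eta^2).
\end{equation}

Choose $M>m$ so large that the six tracks and the two medians are straight in $x\ge M$, and let $\chi(x)=\operatorname{dist}(x,[0,M])^2$. Define
\begin{align*}
G^v&=S^v_\kappa(x,\zeta)-(1-s)S^v_\alpha(x,\xi)-sS^v_\beta(x,\xi')+\chi(x),\\
G^h&=(1-s)S^h_\alpha(x+su,\xi)+sS^h_\beta(x-(1-s)u,\xi')-S^h_\kappa(x,\zeta)+\chi(x).
\end{align*}
Both functions are almost quadratic. Besides nondegenerate forms in $\xi,\xi',\zeta$, their quadratic parts are $x^2$ and $x^2+s(1-s)u^2/2$, respectively.

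A point at which $G^v$ is critical in all variables other than $x$ consists of a point of $V(\alpha^v,\beta^v)$ and a point of $\kappa^v$, both with abscissa $x$. The same is true of $G^h$, $H(\alpha^h,\beta^h)$ and $\kappa^h$, because $\partial_uG^h=0$ says that the points on $\alpha^h$ and $\beta^h$ have equal heights. At such a point the $x$-derivative is $d+\chi'(x)$. Here $d$ is the height of $\kappa^v$ above the median in the first case, and the height of the median above $\kappa^h$ in the second.

In both cases $d$ never vanishes, so there is no critical point with $0\le x\le M$. For $x>M$, both $d$ and $\chi'$ are positive. For $x<0$, all the points involved lie on the initial rays, $d$ is a positive constant of size $O(\eta)$, and $\chi'(x)=2x$. Each function therefore has exactly one critical point, at $x=-d/2$. It involves only points of the initial rays within $O(\eta)$ of the origin, so its critical value is $O(\eta^2)$. By (a), both $c(G^v)$ and $c(G^h)$ are $O(\eta^2)$.

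Now restrict to $x=m$ and $u=0$. Properties (c) and (b) give
$$c(G^v)\le f^v_\kappa-(1-s)f^v_\alpha-sf^v_\beta,\qquad c(G^h)\le(1-s)f^h_\alpha+sf^h_\beta-f^h_\kappa.$$
Adding these and using (\ref{areas}), we find $w\le O(\eta^2)$. This is false for small $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem 1]
After an affine change of coordinates, the first line is vertical, the second is horizontal, and the smallest axis-parallel rectangle containing $\gamma$ is $K=[0,1]^2$. Choose two subarcs $\alpha_v,\beta_v$ of $\gamma$ which cross the strip $0\le x\le1$ and are disjoint except possibly at their endpoints. Choose $\alpha_h,\beta_h$ in the same way for $0\le y\le 1$.

Call a point a \emph{corner} if it is an endpoint of all four arcs. A corner is a vertex of $K$, and two corners must be opposite vertices. If there is a corner, we reflect so that the origin is one, and we name the arcs so that $\alpha_v$ and $\alpha_h$ leave the origin along the same branch of $\gamma$. If there are two, then $\alpha_v=\alpha_h$ and $\beta_v=\beta_h$.

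Let $V=V(\alpha_v,\beta_v)$ and $H=H(\alpha_h,\beta_h)$. A point $z\in V\cap H$ gives $B,T,L,R$ satisfying the required equation. If $B=T$, then $z$ is a common endpoint of $\alpha_v$ and $\beta_v$, so it lies on a vertical side of $K$. This forces $L=R=z$, and $z$ is a corner. The case $L=R$ is symmetric. So assume, for a contradiction, that $V\cap H$ consists of corners.

Parametrize $\alpha_v$ and $\beta_v$ by $[0,1]$ from left to right. The set $Z$ of parameter pairs with equal abscissas meets the boundary of the parameter square only at $(0,0)$ and $(1,1)$, and it separates $(0,1)$ from $(1,0)$. It therefore contains a continuum $C$ joining $(0,0)$ to $(1,1)$. Thus $V$ contains a continuum joining the vertical sides of $K$, and likewise $H$ contains one joining the horizontal sides. These must meet, so there is a corner. Up to this point, the argument is that of \cite{fung}.

Let $(t,t')$ be the times of the last visits of the two arcs to $x=\e$. The only point of $Z$ on the boundary of the quadrant $[t,\infty)\times[t',\infty)$ is $(t,t')$. The analogous statement holds for the first visits to $x=\delta$, with the quadrant pointing the other way. Hence the part of $C$ parametrizing $\alpha_v$ and $\beta_v$ between these visits is a continuum. Its image $V[\e,\delta]\subset V$ joins the two ends of the median of the corresponding subarcs. These continua increase as $\e\to0$ and $\delta\to1$. Their union $V^*$ is connected, contains no corner, and accumulates at both ends of $V$. Define $H[\e,\delta]$ and $H^*$ in the same way.

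We now construct the separating arc. If there are two corners, let $\Omega=K$. If there is one, let $\Omega=[0,2]^2$. In that case we also add to $V$ and $V^*$ the bottom and right sides of $\Omega$, together with the horizontal segment from the right end of $V$ to the right side. Symmetrically, we add to $H$ and $H^*$ the left and top sides, together with the vertical segment from the top end of $H$ to the top side.

In both cases, delete from all these sets the lower left and upper right vertices of $\Omega$. Then $V$ together with the bottom and right sides, and $H$ together with the left and top sides, are disjoint relatively closed sets. The sets $V^*$ and $H^*$ are connected, and each accumulates at both deleted vertices.

Take a smooth function equal to $-1$ on the first closed set and $1$ on the second, and a regular level set between these values. A transverse path from $V^*$ to $H^*$ crosses this level set an odd number of times, so some component $\kappa$ separates $V^*$ from $H^*$. It is either a circle or an arc whose ends converge to deleted vertices. It cannot be a circle or a loop at one vertex, since $V^*$ and $H^*$ both accumulate at both vertices. So $\kappa$ joins the two vertices through the interior of $\Omega$.

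If there is one corner, then $V^*$ contains the bottom side, so it lies on the lower side of $\kappa$ and $H^*$ lies on the upper side. If there are two corners, we can arrange this by rotating $K$ through $\pi$ if necessary.

Given a small $\delta$, choose a regular value $m$ of $x$ on $\kappa$, small enough that for all small $\e$ the line $x=m$ meets $\kappa$ only in $\kappa_x[\e,\delta]$. The continuum $V[\e,\delta]$ misses $\kappa_x[\e,\delta]$, so it lies on one side of it in the strip $\e\le x\le\delta$. It contains a point on $x=m$, and an even number of points of $\kappa$ lie directly beneath that point. So it lies on the lower side, which gives statement (i) of Lemma 2. The same argument for $H[\e,\delta]$ gives (ii). Here we take $\alpha$ to be a common initial subarc of $\alpha_v$ and $\alpha_h$, take $\beta$ likewise, and use an initial subarc of $\kappa$. This contradicts Lemma 2.
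\end{proof}

\begin{crl}
For any two perpendicular directions, every Jordan curve inscribes a rhombus with diagonals in those directions. In particular, every Jordan curve in the Minkowski plane inscribes a square.
\end{crl}

\begin{proof}
Take $s=1/2$ in Theorem 1. The diagonals are then perpendicular and bisect each other.
\end{proof}

Theorem 1 does not extend to other convex quadrilaterals. In the thin rhombus $|x+y|+|x-y|/\e=1$, the distances from an interior point to the curve going right and going down agree to within a factor of $(1+\e)/(1-\e)$, and so do the distances going left and going up. Thus an inscribed quadrilateral with horizontal and vertical diagonals divides both diagonals in nearly the same ratio. Any two different ratios are excluded once $\e$ is small.

We turn to the other Minkowski rectangles. For $a,b\in(0,1)$, let $Q_{a,b}$ be the quadrilateral with vertices $(0,a)$, $(a,0)$, $(1,b)$, $(b,1)$. It is an isosceles trapezoid in the Minkowski plane, being symmetric under $(x,y)\mapsto(y,x)$. Every Minkowski rectangle is similar to some $Q_{a,1-a}$. Theorem 1 covers the case $a=b$.

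\begin{thm}
Let $a\ne b$. Every Jordan curve contains the images of the vertices of $Q_{a,b}$ under some map $(x,y)\mapsto(\lambda x+x_0,\nu y+y_0)$ with $(\lambda,\nu)\neq(0,0)$. These four points are distinct. They form a Minkowski-similar copy of $Q_{a,b}$ if $\lambda\nu\ne0$, and otherwise they lie on one light ray.
\end{thm}

\begin{proof}
We need points $L,B,R,T$ on $\gamma$, not all equal, with
\begin{equation}\label{four}
\begin{aligned}
x_B&=(1-a)x_L+ax_R, &\qquad y_L&=(1-a)y_B+ay_T,\\
x_T&=(1-b)x_L+bx_R, &\qquad y_R&=(1-b)y_B+by_T.
\end{aligned}
\end{equation}
Suppose that there are none. Then $\gamma$ contains no horizontal or vertical segment. Normalize its bounding box to be $[0,1]^2$.

Let $\sigma(t)=(x(t),y(t))$ be a subarc from a leftmost point to a rightmost point. We claim that $x(t)$ is nondecreasing. If not, choose $t_1<t_2$ maximizing $x(t_1)-x(t_2)$, and put $q=x(t_1)$ and $p=x(t_2)$. By maximality, $x\le q$ before $t_2$ and $x\ge p$ after $t_1$. Let $t_0$ be the last time before $t_1$ with $x=p$, and let $t_3$ be the first time after $t_2$ with $x=q$. Then $\sigma[t_0,t_3]$ lies in the strip $p\le x\le q$.

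Let $B$ range over $\sigma[t_0,t_1]$ and $T$ over $\sigma[t_2,t_3]$. Let $L$ and $R$ range independently over a subarc of $\sigma[t_0,t_3]$ joining a lowest point of it to a highest point. In each equation of (\ref{four}), the left side is at most the right side when the point on the left is at one end of its range, and at least the right side when it is at the other end. The Poincar\'e--Miranda theorem gives a solution, and it has $B\neq T$. This contradiction proves the claim.

It follows that $\gamma$ is the union of the graphs $y=f(x)$ and $y=g(x)$ of two continuous functions on $[0,1]$. By symmetry, it is also the union of two graphs $x=\varphi(y)$ and $x=\psi(y)$. Define corners of these four arcs as before. After a reflection, any corner is $(0,0)$ or $(1,1)$, and we name the arcs so that the graphs of $f$ and $\varphi$ agree near each corner. Extend $f$ and $g$ to $\R$ by constants, and extend $\varphi$ and $\psi$ with slope $1$.

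Given $(y_L,y_R)\in\R^2$, put $x_L=\varphi(y_L)$ and $x_R=\psi(y_R)$. Define $x_B,x_T$ by (\ref{four}), and put $y_B=f(x_B)$ and $y_T=g(x_T)$. The map
$$e(y_L,y_R)=\big(y_L-(1-a)y_B-ay_T,\ y_R-(1-b)y_B-by_T\big)$$
differs from the identity by a bounded map, so it has degree $1$. Its zeros lie in $[0,1]^2$ and give solutions of (\ref{four}) on $\gamma$. By assumption, each of them comes from a corner. It remains to show that such a zero has index at most $0$.

By symmetry, consider the corner $(0,0)$. Near $0$, the functions $\varphi$ and $\psi$ are strictly increasing, and their inverses $\tilde f$ and $\tilde g$ agree with $f$ and $g$ for small $x\ge0$. So $(x_L,x_R)$ are positively oriented local coordinates. The $C^1$ function
$$\Phi(x_L,x_R)=(1-b)\left(\int_0^{x_L}\tilde f-\int_0^{x_B}f\right)+a\left(\int_0^{x_R}\tilde g-\int_0^{x_T}g\right)$$
has gradient $((1-b)e_1,\,ae_2)$. For small $x>0$ we have
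$$\Phi(x,x)=0,\qquad \partial_{x_R}\Phi(x,x)=a(1-b)(g(x)-f(x))\ne0.$$
Hence the origin is an isolated critical point of $\Phi$ that is not a local extremum. The index of the gradient at an isolated critical point is the Euler characteristic of its critical groups \cite{chang}. In the plane, the groups in degrees $0$ and $2$ vanish unless the point is a local extremum. So the index is at most $0$, contradicting $\deg e=1$.
\end{proof}

\begin{crl}
Let $A\in SL_2(\R)$ have $|\operatorname{tr}A|>2$. Then every Jordan curve contains four distinct points of the form $z\pm d$ and $z\pm Ad$.
\end{crl}

\begin{proof}
Up to sign and a linear change of coordinates, $A=\operatorname{diag}(k,1/k)$ with $0<k<1$. Apply Theorem 2 with $a=(1-k)/2$ and $b=1-a$. Relative to its center, $Q_{a,b}$ has vertices $\pm\frac12(1,k)$ and $\pm\frac12A(1,k)$, and $A$ commutes with all diagonal maps.
\end{proof}

These points form a nondegenerate parallelogram unless $d$ is an eigenvector of $A$, and we do not know whether that case can always be avoided. The corresponding statement for $|\operatorname{tr}A|<2$ is equivalent to the Euclidean rectangular peg problem.

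\end{document}
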